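\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

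\title{Divergence of the virial expansion for a gas of 2D anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ideal gas of anyons with statistics parameter $\alpha$ interpolates between the free Bose and Fermi gases, whose virial expansions converge. We prove that, for every non-integer $\alpha$, its virial and fugacity expansions have zero radius of convergence, and we find the exact growth rate of their coefficients. We also prove that the thermodynamic pressure is smooth at low density and has these series as asymptotic expansions. The divergence is caused by long exchange cycles whose particles line up on a circle. Along such a cycle the magnetic interactions can be gauged away, which leaves a one-dimensional system with short-range interactions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}

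When two identical particles are exchanged in the plane, their wave-function may acquire any phase $e^{\im\pi\alpha}$. Even and odd integers $\alpha$ give bosons and fermions, and the other values give anyons. A gas of anyons is a true many-body problem even when no force acts between the particles, and its equation of state is unknown. See~\cite{Myr,Lun} for reviews.

The main approach at positive temperature has been the virial expansion of the pressure in powers of the density. The second coefficient was computed in 1985~\cite{ASWZ,Dow}. The third has an exact mirror symmetry~\cite{Sen} and is known numerically~\cite{MMO}. All coefficients are known to second order in perturbation theory around bosons and fermions~\cite{DO1}. The work closest to ours is that of Kristoffersen, Mashkevich, Myrheim and Olaussen~\cite{KMMO}. They evaluated the fourth coefficient numerically, and used Brownian loops to show that every coefficient is finite.

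To our knowledge, it has remained open whether the series converges, and whether it describes the pressure in the thermodynamic limit. The convergence theorems for quantum gases with scalar pair potentials~\cite{Gin,Uel} do not apply. Soluble cases point towards convergence: it holds for bosons, for fermions, for anyons in the lowest Landau level~\cite{DO2}, and in the tree approximation of~\cite{KMMO}. We answer both questions here. The series is asymptotic to the pressure, and it diverges unless $\alpha$ is an integer.

\subsection{The model}

For a bounded open set $\Lambda\subset\R^2$, consider
\[
H_{N,\Lambda}:=\frac12\sum_{j=1}^N\Big(-\im\nabla_{\mathbf x_j}+\alpha\sum_{l\ne j}\frac{(\mathbf x_j-\mathbf x_l)^\perp}{|\mathbf x_j-\mathbf x_l|^2}\Big)^2
\]
on $L^2_{\rm sym}(\Lambda^N)$. We take the Friedrichs extension from smooth functions whose support is compact in $\Lambda^N$ and avoids the diagonals $\mathbf x_j=\mathbf x_l$. By scale invariance we may set the temperature equal to one. The grand-canonical partition function is
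\[
\Xi_\Lambda(z):=\sum_{N\ge0}z^N\operatorname{Tr}e^{-H_{N,\Lambda}},\qquad |z|<1 .
\]
Write $[z^n]F$ for the $n$-th Taylor coefficient of $F$ at $0$, and $\Lambda_R=(0,R)^2$ for integer $R$. The cluster coefficients are
\[
b_n:=\lim_{R\to\infty}R^{-2}\,[z^n]\ln\Xi_{\Lambda_R}(z).
\]
We recall in Section~\ref{sec:prelim} why these limits exist. One has $b_1=1/(2\pi)$. The virial coefficients $a_n$ are defined by the identity of formal series
\[
\sum_{n\ge1}b_nz^n=\sum_{n\ge1}a_n\rho(z)^n,\qquad \rho(z):=\sum_{n\ge1}nb_nz^n .
\]

\subsection{Main results and discussion}

\begin{theorem}[\textbf{Growth of the coefficients}]\label{thm:growth}\mbox{}\\
For every $\alpha\in\R\setminus\Z$,
\[
\limsup_{n\to\infty}\frac{\ln n}{n}\,|b_n|^{1/n}=\frac{|\sin\pi\alpha|}{2\pi^2e},
\qquad
\limsup_{n\to\infty}\frac{\ln n}{n}\,|a_n|^{1/n}=\frac{|\sin\pi\alpha|}{\pi e}.
\]
In particular, $\sum b_nz^n$ and $\sum a_n\rho^n$ have zero radius of convergence.
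\end{theorem}

\begin{theorem}[\textbf{Relation with the pressure}]\label{thm:pressure}\mbox{}\\
There is $z_0>0$ such that, for every $\alpha\in\R$, the limit
\[
P(z):=\lim_{R\to\infty}R^{-2}\ln\Xi_{\Lambda_R}(z)
\]
exists in $C^\infty([0,z_0])$. Its Taylor series at $0$ is $\sum b_nz^n$. As a function of the density $\rho=zP'(z)$, it is smooth for small $\rho\ge0$, with Taylor series $\sum a_n\rho^n$.
\end{theorem}

Thus the pressure is analytic at zero density for bosons and fermions only.

The following heuristic explains the growth rate. A cycle of $k$ particles placed at spacing $d$ on a circle has weight $e^{-kd^2/2}$ and encloses an area $A\approx k^2d^2/(4\pi)$. Each particle inside picks up an Aharonov--Bohm phase. This suggests a contribution
\begin{equation}\label{eq:heur}
e^{\im\pi\alpha(k-1)}\,e^{-kd^2/2}\,\frac1{(n-k)!}\Big(\frac{e^{2\pi\im\alpha}-1}{2\pi}A\Big)^{n-k}
\end{equation}
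to $b_n$. Its modulus is largest for $k\approx n/\ln n$ and $d^2\approx2\ln n$, where it has the size stated in Theorem~\ref{thm:growth}. However, its phase turns by a right angle when $k$ increases by one. The terms therefore nearly cancel, and the difficulty is to show that the corrections to~\eqref{eq:heur} do not make the cancellation complete.

We do this with the idea that Rougerie and Yang~\cite{RY} used for anyons in a thin wave-guide. Where particles are ordered along a line, their relative angles have single-valued branches. The long-range magnetic interaction is then a pure gauge, and only a short-range effect survives, at the places where the order fails. Here there is no trap, but the particles of a long cycle form such a guide by themselves. Proposition~\ref{prop:reduction} converts their interactions into an area term and a short-range interaction along the cycle. The resulting one-dimensional system can be summed over $k$ using Landau levels.

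Other ingredients also have a history. The decoupling of anyons in disjoint simply connected regions is used in~\cite{LS}, following Lundholm and Solovej. Large droplets cause the essential singularity at a first-order transition~\cite{Lan,Isa}, and a similar quantization of a droplet boundary appears in~\cite{Vol}. Our droplets contain gas at the rotated fugacity $ze^{\pm2\pi\im\alpha}$, which recalls the phases of Roberge and Weiss~\cite{RW}. Cutting a path into irreducible pieces is a method of Ornstein--Zernike theory~\cite{CIV}. The contour weights used for Theorem~\ref{thm:pressure} are those of Pirogov--Sinai theory~\cite{Zah}.

After the preliminaries, Sections~\ref{sec:upper} and~\ref{sec:lower} give the upper and lower bounds that make up Theorem~\ref{thm:growth}. Section~\ref{sec:pressure} proves Theorem~\ref{thm:pressure} and does not depend on them.

\section{Preliminaries}\label{sec:prelim}

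We recall the loop representation, prove two geometric estimates, and state the tree bounds that we need. We identify $\R^2$ with $\mathbb C$.

\subsection{Loop representation}

If a path $\Gamma$ avoids $0$ on an interval $X$, let $\theta_X(\Gamma)$ be the variation of its argument there. For a closed path, $\wind(\Gamma)$ is the winding number around $0$. The angles used below are defined almost everywhere, and we give them the value $0$ otherwise. Statements about paths hold up to null sets.

A \emph{loop} of length $k=k(\omega)\ge1$ is a continuous map $\omega:\R/k\Z\to\mathbb C$. Its \emph{strands} are the paths $\omega(\cdot+a)$, $a=1,\dots,k$. For a finite family $\sC$ of loops, $k(\sC)$ is the total length and $D(\sC)$ is the largest modulus of a point on a loop. Set
\begin{gather*}
Q(\omega):=\sum_{l=1}^{k-1}Q_l(\omega),\qquad Q_l(\omega):=\wind\big(\omega(\cdot+l)-\omega\big),\\
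\lk(\omega,\sC):=\frac1{2\pi}\sum_{c\text{ strand of }\sC}\theta_{[0,k]}(\omega-c),\qquad
\zeta(\omega,\sC):=e^{2\pi\im\alpha\lk(\omega,\sC)}-1 .
\end{gather*}
The number $\lk(\omega,\sC)$ is an integer, since $\prod_c(\omega-c)$ is a closed path. For two loops it is symmetric.

Let $\B_k$ be the Brownian bridge measure from $0$ to $0$ in time $k$, with mass $1/(2\pi k)$. On loops $\omega=y+\omega^0$ define
\[
\mu_z(\mathrm d\omega):=\sum_{k\ge1}\frac{z^k}{k}\,e^{\im\pi\alpha Q(\omega)}\dd y\;\B_k(\mathrm d\omega^0).
\]
Apply the Feynman--Kac--It\^o formula~\cite{BHL} on relatively compact subsets of $\Lambda^N$ that avoid the diagonals, and exhaust. The diagonals are polar, and the magnetic phase is $\alpha$ times the total angle swept by all pairs. Its sign is irrelevant by reflection. Decomposing permutations into cycles, as in~\cite{Gin,KMMO}, gives
\begin{equation}\label{eq:loopgas}
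\Xi_\Lambda(z)=\sum_{m\ge0}\frac1{m!}\int_{\omega_i\subset\Lambda}\prod_{i<j}\big(1+\zeta(\omega_i,\omega_j)\big)\prod_{i=1}^m\mu_z(\mathrm d\omega_i).
\end{equation}

Let $\varphi^T(\omega_1,\dots,\omega_m)$ be the sum of $\prod_{ij\in G}\zeta(\omega_i,\omega_j)$ over connected graphs $G$ on $m$ vertices. The formal logarithm of~\eqref{eq:loopgas} is obtained by replacing the first product by $\varphi^T$. By Lemma~\ref{lem:gauge} below, $\varphi^T$ vanishes unless the convex hulls of the loops form a connected set. Dominated convergence then gives the formula of~\cite{KMMO},
\begin{equation}\label{eq:bn}
b_n=[z^n]\sum_{m\ge1}\frac1{m!}\int_{\omega_1(0)=0}\varphi^T(\omega_1,\dots,\omega_m)\prod_{i=1}^m\mu_z(\mathrm d\omega_i),
\end{equation}
where the integral over the base point of $\omega_1$ is omitted. We call the families in~\eqref{eq:bn} \emph{clusters}. The coefficients are even and $2$-periodic in $\alpha$. Until Section~\ref{sec:pressure} we therefore fix $0<\alpha<1$ and put
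\[
c_\alpha:=\frac{\sin\pi\alpha}{2\pi^2},\qquad\text{so that}\qquad|e^{2\pi\im\alpha}-1|=4\pi^2c_\alpha .
\]
Positive constants $c,C$ may depend on $\alpha$ and change from line to line.

\subsection{Gauge and area estimates}

The \emph{steps} of $\omega$ are $\gamma_j(s)=\omega(j-1+s)-\omega(j-1)$ for $0\le s\le1$. Put $\xi_j=\gamma_j(1)$ and $\iota(s)=s$, and let $\|\cdot\|$ be the supremum norm. Define
\[
\cE:=\sum_{j=1}^k|\xi_j|^2,\qquad \cO:=\sum_{j=1}^k\|\gamma_j-\xi_j\iota\|^2,\qquad
\cS:=\sum_{j=1}^k\big(1+\|\gamma_j\|^2\big).
\]
Then $\cS\le k+2\cE+2\cO$. Under $\B_k$, the paths $\gamma_j-\xi_j\iota$ are independent standard bridges, and $(\xi_j)$ is an independent standard Gaussian on $\{\sum\xi_j=0\}$. Hence
\begin{equation}\label{eq:gauss}
\int e^{(\frac12-\varepsilon)\cE+\cO}\dd\B_k\le(C/\varepsilon)^k,\qquad 0<\varepsilon\le\tfrac12 .
\end{equation}
Let $\bar\omega$ be the polygon that interpolates the \emph{vertices} $\omega(j)$, $j\in\Z$. Its signed and absolute areas are
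\[
\cA:=\int\wind(\bar\omega-y)\dd y=\frac12\sum_{i<j}\xi_i\wedge\xi_j,\qquad V:=\int|\wind(\bar\omega-y)|\dd y .
\]

\begin{lemma}[\textbf{Gauging away separated loops}]\label{lem:gauge}\mbox{}\\
If $\omega'$ can be contracted to a point $y$ without meeting the range of $\omega$, then $\lk(\omega,\omega')=k(\omega')\wind(\omega-y)$. Moreover, for every family $\sC$,
\begin{equation}\label{eq:G}
\int|\zeta(\omega,\sC+y)|\dd y\le\big|e^{2\pi\im\alpha k(\sC)}-1\big|\,V(\omega)+2\pi\big(1+D(\sC)^2\big)\cS(\omega).
\end{equation}
\end{lemma}

\begin{proof}
The first claim is the homotopy invariance of $\wind\prod_c(\omega-c)$. It implies that
\begin{equation}\label{eq:far}
\lk(\omega,\sC+y)=k(\sC)\wind(\bar\omega-y)
\end{equation}
whenever $|y-\omega(j-1)|>D(\sC)+\|\gamma_j\|$ for all $j$. These $y$ contribute at most the first term in~\eqref{eq:G}. The others fill an area of at most $\pi(1+D^2)\cS$, and $|\zeta|\le2$.
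\end{proof}

Let $e_q=k^{-1}|\sum_j\xi_je^{-2\pi\im qj/k}|^2$ and $\cE'=\cE-e_1$. Fourier expansion of the vertices gives
\begin{equation}\label{eq:fourier}
\cE=\sum_{q=1}^{k-1}e_q,\qquad \cA=\frac14\sum_{q=1}^{k-1}\cot\Big(\frac{\pi q}k\Big)e_q .
\end{equation}

\begin{lemma}[\textbf{Isoperimetric inequality with remainder}]\label{lem:iso}\mbox{}\\
If $\cA\ge0$, then $4\pi V\le k(\cE-\cE'/4)$. In particular $4\pi V\le k\cE$ for every loop.
\end{lemma}

\begin{proof}
Let $V_\pm$ be the integrals of the positive and negative parts of $y\mapsto\wind(\bar\omega-y)$. These parts are integer-valued. Their total variations add up to at most the perimeter, which is at most $\sqrt{k\cE}$. The sharp Sobolev inequality $\sqrt{4\pi}\|f\|_2\le\int|\nabla f|$ gives $4\pi(\sqrt{V_+}+\sqrt{V_-})^2\le k\cE$. Hence $4\pi(2V-\cA)\le k\cE$. Also $4\pi\cA\le k(\cE-\cE'/2)$, by~\eqref{eq:fourier} and $\cot x\le1/x$ on $(0,\pi)$. Add the two bounds. The last claim follows by reflection.
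\end{proof}

\subsection{Tree bounds}

The following facts are standard~\cite{Pen,KP,Uel}. Let $\zeta$ be a symmetric function on a measure space, with $|1+\zeta|\le1$. Penrose's inequality states that $|\varphi^T|\le\sum_T\prod_{ij\in T}|\zeta(\omega_i,\omega_j)|$, where $T$ runs over spanning trees. Suppose that a positive measure $\fm$ and a function $a\ge0$ satisfy
\begin{equation}\label{eq:KP}
\int|\zeta(\omega,\omega')|\,e^{a(\omega')}\,\fm(\mathrm d\omega')\le a(\omega)\qquad\text{for all }\omega .
\end{equation}
Then, by induction on the depth of the trees,
\begin{equation}\label{eq:trees}
\sum_{m\ge1}\frac1{(m-1)!}\int\sum_T\prod_{ij\in T}|\zeta(\omega_i,\omega_j)|\prod_{i=2}^m\fm(\mathrm d\omega_i)\le e^{a(\omega_1)} .
\end{equation}
If also $\int e^a\dd\fm<\infty$, then for any activity dominated by $\fm$ the cluster series converges absolutely and its exponential is the partition function~\cite[Theorem~1]{Uel}.

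\section{Coefficient upper bounds}\label{sec:upper}

In this section and the next, $n_0$ is a large integer and
\[
L:=\ln n_0,\qquad n_0\le n\le n_0+L^2,\qquad \fM_n:=\Big(\frac{c_\alpha n}{eL}\Big)^n .
\]
All estimates are uniform in $n$, and $o(\cdot)$ refers to $n_0\to\infty$.

\begin{theorem}[\textbf{Upper bounds for cluster coefficients}]\label{thm:upper}\mbox{}\\
We have $|b_n|\le\fM_n\,e^{Cn\ln L/L}$.
\end{theorem}

The proof also identifies the clusters that matter. We use the parameters
\[
d:=\sqrt{2L},\qquad r_0:=L^{5/4}/n_0,\qquad J:=2\big\lfloor n_0L^{-3/2}/2\big\rfloor .
\]
Note that $r_0J\le L^{-1/4}$ and $n\ln L/L=o(JL)$. A quantity is \emph{negligible} if it is $O(\fM_ne^{-cJL})$ for some $c>0$. For instance $r_0^{-n}$ is negligible. A loop is \emph{short} if its length is at most $J$, and \emph{long} otherwise. We abbreviate
\[
U(\omega):=2\pi c_\alpha(1+1/L)\,V(\omega).
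\]

\begin{lemma}[\textbf{Convergence for bounded lengths}]\label{lem:KP}\mbox{}\\
Let $J\le K\le n$ and $n_0^{-2}\le r\le(1-5/L)/(c_\alpha K)$. Set
\[
\fm^0:=\sum_{k\le J}\frac{r^k}k\,\B_k+\sum_{J<k\le K}\frac{L^{-2k}}k\,\B_k ,
\]
and let $\fm$ be its integral over translations. Then~\eqref{eq:KP} holds with $a=rU+L^{-3}\cS$, and
\[
\int k\,e^a\dd\fm^0\le\frac r{2\pi}(1+CL^{-3}).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:iso} gives $a+L^{-3}\cS\le(\frac12-\frac1L)\cE+\cO+k$ for $k\le K$. Since $r\le CL^{3/2}/n_0$, the bound~\eqref{eq:gauss} yields
\[
\int_{k\ge2}k\cS e^a\dd\fm^0\le L^3\sum_{k\ge2}(CLr)^k+L^3\sum_{k>J}(C/L)^k\le rL^{-3}.
\]
Loops of length one have $V=0$. They contribute $\frac r{2\pi}(1+O(L^{-3}))$ to $\int e^a\dd\fm^0$, and $O(r)$ to $\int\cS e^a\dd\fm^0$. A loop based at $0$ satisfies $1+D^2\le k\cS$. By~\eqref{eq:G}, the left side of~\eqref{eq:KP} is thus at most $2\pi c_\alpha r(1+CL^{-3})V+Cr\cS\le a$.
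\end{proof}

Let $\nu_z$ be the complex measure on clusters that appears in~\eqref{eq:bn}, restricted to clusters of short loops.

\begin{lemma}[\textbf{The gas of short loops}]\label{lem:short}\mbox{}\\
For $|z|\le r_0$,
\[
\int_{k(\sC)\ge2}k(\sC)\dd|\nu_z|\le CL^{-3}|z|,\qquad
\int e^{c\,d\,D(\sC)}\dd|\nu_z|\le n_0^{-1/2}.
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:KP} with $K=J$ and $r=2r_0$. By~\eqref{eq:trees}, $|\nu_r|$ has mass at most $\frac r{2\pi}(1+CL^{-3})$. Exactly $\frac r{2\pi}$ comes from $k(\sC)=1$. The first bound follows from $k(|z|/r)^{k}\le|z|/r$.

Loops joined by a nonzero factor $\zeta$ have intersecting convex hulls. In each contributing tree, $D(\sC)$ is therefore at most the sum of the diameters along some path from $\omega_1$. We sum over that path and use~\eqref{eq:trees} for the subtrees attached to it. By~\eqref{eq:G} and Lemma~\ref{lem:iso}, integrating an edge of the path over translations gives at most $C\,(k\cS)(\omega)\,(k\cS)(\omega')$. The second integral is thus at most $\sum_{l\ge1}C^{l-1}\beta^l$, with
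\[
\beta:=\int(k\cS)^2e^{a+cd\diam\omega}\dd\fm^0 .
\]
Here $a\le CL^{-1/4}\cS$ and $d\diam\omega\le2kL+\cS$. For small $c$, \eqref{eq:gauss} gives $\beta\le\sum_{k\ge1}(Cr_0n_0^{2c})^k\le n_0^{-2/3}$.
\end{proof}

The effect of the short loops on a long one is described by
\[
\Psi_z(\omega):=\int\nu_z(\mathrm d\sC)\int\zeta(\omega,\sC+y)\dd y,\qquad
\sigma(z):=\int\big(e^{2\pi\im\alpha k(\sC)}-1\big)\,\nu_z(\mathrm d\sC).
\]
By~\eqref{eq:G} and Lemma~\ref{lem:short}, both are holomorphic for $|z|\le r_0$, and
\begin{equation}\label{eq:Psi}
|\Psi_z|\le|z|U+\cS/L,\qquad \sigma(z)=\frac{e^{2\pi\im\alpha}-1}{2\pi}\,z\,\big(1+O(L^{-3})\big).
\end{equation}
In particular $|\sigma(z)\cA|\le|z|U$ and $|\sigma(z)|\le r_0/3$.

\begin{prop}[\textbf{Reduction to one long loop}]\label{prop:one}\mbox{}\\
Up to a negligible error,
\begin{equation}\label{eq:one}
b_n=\sum_{J<k\le n}\frac1k\int[z^{n-k}]\,e^{\im\pi\alpha Q+\Psi_z}\dd\B_k .
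\end{equation}
\end{prop}

\begin{proof}
Clusters without long loops contribute $O(r_0^{-n})$ to~\eqref{eq:bn}, by Lemma~\ref{lem:short}.

Next consider clusters with at least two long loops, the longest having length $K$. Apply Lemma~\ref{lem:KP} with $r=(1-5/L)/(c_\alpha K)$. The long loops have total length at least $K+J$, and $L^2r\le L^4e^{-L}$. By~\eqref{eq:trees}, these clusters contribute at most
\[
r^{-n}(L^2r)^{K+J}\le e^{6n/L}(c_\alpha K)^ne^{-(L-4\ln L)(K+J)}\le\fM_n\,e^{Cn\ln L/L-JL/2}.
\]
The last step maximizes over $K$. The sum over $K\le n$ is negligible.

If there is exactly one long loop $\omega$, translation invariance lets us pin it at the origin. Removing $\omega$ from a connected graph leaves connected components $\sC$. The sum over the nonempty sets of edges from $\omega$ to $\sC$ equals $\zeta(\omega,\sC)$. Summing over the components gives $e^{\Psi_z(\omega)}$.
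\end{proof}

We now measure the distance from a loop to the optimal circle of~\eqref{eq:heur}. If $\cA\ge0$, set
\begin{equation}\label{eq:Delta}
\Delta(\omega):=\big(\sqrt{kL}-\sqrt n\big)^2+\min_{|v|=d}\sum_{j=1}^k\|\gamma_j-v_j\iota\|^2,\qquad v_j:=v\,e^{2\pi\im j/k}.
\end{equation}
If $\cA<0$, use $v_j=ve^{-2\pi\im j/k}$ instead. From now on $v_j$ refers to a minimizer.

\begin{lemma}[\textbf{Concentration near circles}]\label{lem:conc}\mbox{}\\
There is $c_0>0$ with the following property. If $R_z(\omega)$ is holomorphic for $|z|\le r_0$ and $|R_z|\le2^k\exp(|z|U+\cS/L+c_0\Delta)$ there, then
\[
\sum_{k\le n}\int\big|[z^{n-k}]R_z\big|\dd\B_k\le\fM_n\,e^{Cn\ln L/L}.
\]
\end{lemma}

\begin{proof}
By reflection we may assume $\cA\ge0$. Put
\[
x=\frac{\cE-\cE'/4}{2n},\qquad y=\frac{kL}n,\qquad\Theta=(\sqrt x-1)^2+(\sqrt y-1)^2 .
\]
For each $\omega$, use Cauchy's estimate at radius $r=\min(r_0,n/U)$. Lemma~\ref{lem:iso} gives
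\[
r^{k-n}e^{rU}\le r_0^k(e/r)^n\le L^{5k/4}e^{-ny}\,\fM_n\,e^{2n+n/L}\max\big(xy,CL^{-1/4}\big)^n .
\]
For large $L$ we have $x+y-2-\ln\max(xy,CL^{-1/4})\ge\Theta$, because $x-1-\ln x\ge(\sqrt x-1)^2$. Since $nx=\cE/2-\cE'/8$, we obtain
\[
\big|[z^{n-k}]R_z\big|\le\fM_ne^{n/L}(2L^{5/4})^k\exp\big(\cE/2-\cE'/8-n\Theta+\cS/L+c_0\Delta\big).
\]
Parseval's identity gives $\min_v\sum|\xi_j-v_j|^2=\cE'+(\sqrt{e_1}-\sqrt{2ny})^2$, and $2nx=e_1+\frac34\cE'$. Therefore
\[
\Delta\le C(\cO+\cE'+n\Theta),\qquad kL+\cE\le Cn(1+\Theta).
\]
For small $c_0$ it follows that
\[
\big|[z^{n-k}]R_z\big|\le\fM_n\,e^{Cn\ln L/L}\,L^{-2k}\,e^{(\frac12-\frac1L)\cE+\cO}.
\]
Now integrate using~\eqref{eq:gauss}, and sum over $k$.
\end{proof}

Theorem~\ref{thm:upper} follows from Proposition~\ref{prop:one}, the bound~\eqref{eq:Psi} and Lemma~\ref{lem:conc}.

\section{Coefficient lower bounds}\label{sec:lower}

Here we evaluate the oscillating sum~\eqref{eq:one}, and then finish the proof of Theorem~\ref{thm:growth}.

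\begin{theorem}[\textbf{Asymptotics of cluster coefficients}]\label{thm:lower}\mbox{}\\
There are complex numbers $Z$ and $z_*$, depending on $n_0$ but not on $n$, such that
\[
b_n=2\Re\big(Zz_*^{-n}\big)+o\big(|Zz_*^{-n}|\big),\qquad n_0\le n\le n_0+L^2 .
\]
They satisfy
\begin{equation}\label{eq:zstar}
|Zz_*^{-n}|=\fM_n\,e^{O(n\ln L/L)},\qquad \arg z_*=-\pi\alpha-\frac\pi2+\frac{\pi+o(1)}{2L}.
\end{equation}
\end{theorem}

Throughout the section $|z|\le r_0$, $w:=e^{\im\pi\alpha}z$ and $\eta:=1/100$. A loop is \emph{round} if $\cA\ge0$ and $\Delta\le\eta^3JL$. By~\eqref{eq:Delta} and~\eqref{eq:fourier}, round loops satisfy
\begin{equation}\label{eq:round}
kL\sim n,\qquad J=o(k),\qquad k=o(JL),\qquad \cE\sim2n,\qquad\cA\ge ck\cE .
\end{equation}

\subsection{Dimensional reduction along a round loop}

An \emph{interval} $X$ is a time interval with integer endpoints. Its length is $|X|$, and sums over $j\in X$ run over its steps. Put
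\[
\cE_X:=\sum_{j\in X}|\xi_j|^2,\qquad\Delta_X(v):=\sum_{j\in X}\|\gamma_j-v\iota\|^2 .
\]
We call $X$ \emph{straight} if $\Delta_X(v)\le\eta^2d^2|X|$ for some $|v|=d$, and \emph{crooked} otherwise. On a straight interval the path stays in a thin guide:
\begin{equation}\label{eq:guide}
|\omega(t)-\omega(s)-(t-s)v|\le2\eta d|X|\qquad(s,t\in X).
\end{equation}

We define local versions of $Q$ and $\Psi_z$. For $l\ge1$, let $q_{j,l}$ be the winding number of $(s,t)\mapsto\omega(s+t)-\omega(s)$ along the positively oriented boundary of $[j,j+1]\times[l,l+1]$. It depends only on the path on $[j,j+l+2]$. For a loop,
\begin{equation}\label{eq:q}
\sum_{j=1}^kq_{j,l}=Q_l-Q_{l+1}\qquad(1\le l\le k-2).
\end{equation}
For $m\ge1$ and $X=[j-m,j+m]$, set
\begin{align*}
\wind_X(y)&:=\Big\lceil\frac{\theta_X(\bar\omega-y)}{2\pi}\Big\rceil,\qquad
\lk_X(\sC,y):=\sum_{c\text{ strand of }\sC}\Big\lceil\frac{\theta_X(\omega-c-y)}{2\pi}\Big\rceil,\\
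F_{j,m}(\sC,y)&:=e^{2\pi\im\alpha\lk_X(\sC,y)}-1-\big(e^{2\pi\im\alpha k(\sC)}-1\big)\wind_X(y).
\end{align*}
Let $\Pi_{j,m}$ be the set of $y$ such that $|y-\omega(j)|\le md/4$, and $|y-\omega(j)|<|y-\omega(i)|$ whenever $0<|i-j|\le m$. Define
\[
h_{j,m}:=\int\nu_z(\mathrm d\sC)\int_{\Pi_{j,m}}F_{j,m}(\sC,y)\dd y,\qquad h_{j,0}:=0 .
\]
For $2\le|X|\le J$, the potential $\Phi_X$ is the sum of those of the following two terms that apply:
\[
2\pi\im\alpha\,l\,q_{j,l}\ \text{ if }X=[j,j+l+2],\ l\ge1;\qquad
h_{j,m}-h_{j,m-1}\ \text{ if }X=[j-m,j+m].
\]
It is holomorphic in $z$, depends only on the sequence of steps in $X$, and is invariant under rotations of the plane.

\begin{lemma}[\textbf{Short range of the potentials}]\label{lem:local}\mbox{}\\
{\rm(i)} If $X$ is straight, then $|\Phi_X|\le e^{-cL|X|}$.\\
{\rm(ii)} If $|Y|\le J$, then $\big|\Re\sum_{X\subset Y}\Phi_X\big|\le CL^{-1/4}(L|Y|+\cE_Y)$.
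\end{lemma}

\begin{proof}
(i) Suppose $[j,j+l+2]$ is straight. By~\eqref{eq:guide}, the map defining $q_{j,l}$ takes values in the half-plane $\{x\cdot v>0\}$. The argument is single-valued there, as in the gauge of~\cite{RY}, so $q_{j,l}=0$.

Now let $X=[j-m,j+m]$. Each side of the polygon sweeps an angle less than $\pi$, so $\int_{\Pi_{j,m}}|F_{j,m}|\le Cm^3L$. Since $|\nu_z|$ has mass at most $r_0$, this settles the case $m<100$. For $m\ge100$ put $\varrho=md$. We claim that
\begin{equation}\label{eq:same}
\mathbf 1_{\Pi_{j,m}}F_{j,m}=\mathbf 1_{\Pi_{j,m-1}}F_{j,m-1}\qquad\text{if }D(\sC)\le\eta\varrho .
\end{equation}
The other clusters have mass at most $e^{-cLm}$ by Lemma~\ref{lem:short}, so~\eqref{eq:same} implies (i).

Take $j=0$, $\omega(0)=0$ and $v=d$. Let $\Gamma$ be $\bar\omega$ or one of the paths $\omega-c$. Then $|\Gamma(s)-sd|\le\delta:=5\eta\varrho$ on $X$. We only need to consider $|y|\le\varrho/4$.

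If $|\Im y|>\delta$, then $\Gamma-y$ stays in an open horizontal half-plane. On either window it runs from negative to positive real part. Its angle lies in $(0,\pi)$ if $\Im y>0$, and in $(-\pi,0)$ if $\Im y<0$. So the ceilings all equal $1$ or all equal $0$, and both sides of~\eqref{eq:same} vanish.

Let $|\Im y|\le\delta$, with $y$ in one of the two cells. Comparing with the vertex $i$ for which $id$ is nearest to $\Re y$ gives $|y|\le2\delta+d/2\le3\delta$. The vertices $\pm m$ are then farther from $y$ than $\omega(0)$, and $y$ belongs to both cells. For $m-1\le|s|\le m$, the direction of $\Gamma(s)-y$ is within $\pi/8$ of that of $s$. Hence $\theta_{[-s,s]}(\Gamma-y)$ avoids $2\pi\Z$ for $m-1\le s\le m$. The ceilings agree by continuity, which proves~\eqref{eq:same}.

(ii) Let $Y=[0,M]$. The terms with $q_{j,l}$ are imaginary, and the others add up to $\sum_jh_{j,\min(j,M-j)}$. Consider the indices $j\le M/2$ with $2^l\le j<2^{l+1}$. Each lies in the window of every other, so their cells $\Pi_{j,j}$ are disjoint. The cells lie in a disc of radius $\rho_l=2^ld+(2^{l+2}\cE_Y)^{1/2}$. The windows cover an arc $\Sigma$ of the polygon whose Euclidean length is at most $\rho_l$, and
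\[
|F_{j,j}(\sC,y)|\le4+\frac1\pi\int_\Sigma\frac{|\mathrm dx|}{|x-y|}.
\]
These indices therefore contribute at most $Cr_0\rho_l^2$. Summing over $l$, and treating $j>M/2$ in the same way, gives $Cr_0M(LM+\cE_Y)$. Finally $r_0M\le L^{-1/4}$.
\end{proof}

\begin{prop}[\textbf{Reduction to one dimension}]\label{prop:reduction}\mbox{}\\
For a round loop,
\[
\im\pi\alpha Q+\Psi_z=\im\pi\alpha(k-1)+\sigma(z)\cA+\sum_X\Phi_X+O(e^{-cJL}),
\]
where $X$ runs over the intervals of $\R/k\Z$ with $2\le|X|\le J$.
\end{prop}

\begin{proof}
Put $m=J/2$ and $\varrho=md$, so that $\Delta\le\eta^3md^2$. Let $\omega_0$ be a circle with $\omega_0'(s)=ve^{2\pi\im s/k}$. For $T=|t-s|\le k/2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:chord}
\begin{gathered}
\big|\omega(t)-\omega(s)-\omega_0(t)+\omega_0(s)\big|\le\eta d\max(T,m),\\
\text{while}\qquad|\omega_0(t)-\omega_0(s)|\ge\tfrac2\pi dT .
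\end{gathered}
\end{equation}
The same holds for $\bar\omega$. Also $\|\gamma_j\|\le d+\sqrt\Delta\le\eta\varrho$.

By~\eqref{eq:chord}, $Q_l=1$ for $m\le l\le k-m$. Since $Q_l=Q_{k-l}$, summation by parts in~\eqref{eq:q} gives
\[
Q=k-1+2\sum_{l=1}^{J-2}\sum_{j=1}^kl\,q_{j,l}.
\]

Next, $\Psi_z-\sigma\cA=\int\nu_z(\mathrm d\sC)\int F\dd y$, where
\[
F(\sC,y):=\zeta(\omega,\sC+y)-\big(e^{2\pi\im\alpha k(\sC)}-1\big)\wind(\bar\omega-y).
\]
We must compare this with $\sum_jh_{j,m}$. By~\eqref{eq:G}, \eqref{eq:round} and Lemma~\ref{lem:short}, clusters with $D(\sC)>\eta\varrho$ contribute $O(e^{-cJL})$ to each. For the other clusters we show that $F=\sum_j\mathbf 1_{\Pi_{j,m}}F_{j,m}$ almost everywhere.

\emph{Points farther than $\varrho/4$ from all vertices.} These lie in no cell. By~\eqref{eq:far}, $F$ vanishes once we know that $\wind(\bar\omega-y)\in\{0,1\}$. Let $\tilde\omega$ be the polygon that interpolates $\bar\omega$ at equally spaced times, with spacing between $m$ and $2m$. By~\eqref{eq:chord}, $|\tilde\omega'-\omega_0'|\le2\eta d$ and $|\tilde\omega-\bar\omega|\le6\eta\varrho$. The first bound shows that all convex combinations of $\tilde\omega$ and $\omega_0$ are simple curves. So $\tilde\omega$ is simple and positively oriented. The second shows that $\tilde\omega$ and $\bar\omega$ have the same winding number around $y$.

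\emph{Other points.} Vertices whose indices are at cyclic distance more than $m$ are more than $\varrho/2$ apart. Hence $y$ lies in exactly one cell $\Pi_{j,m}$, that of its nearest vertex. Let $\Gamma$ be $\bar\omega$ or one of the paths $\omega-c$. For $s\in X':=[j+m,j+k-m]$, \eqref{eq:chord} gives
\[
\big|\Gamma(s)-y-\omega_0(s)+\omega_0(j)\big|\le\tfrac12|\omega_0(s)-\omega_0(j)| .
\]
The chord $\omega_0(s)-\omega_0(j)$ turns by $\pi-o(1)$ on $X'$, so $\theta_{X'}(\Gamma-y)\in(\pi/2,3\pi/2)$.

At times $j-m$ and $j-m+k$, the path $\Gamma-y$ is within $\eta\varrho$ of the point $\omega(j-m)-y$, whose modulus exceeds $\varrho/4$. Its angle between these times is thus $2\pi n_\Gamma+\epsilon_\Gamma$, with $n_\Gamma\in\Z$ and $|\epsilon_\Gamma|<\pi/4$. The strands of $\sC$ occupy the same set of points at both times, so their $\epsilon_\Gamma$ add up to zero. Hence $\lk(\omega,\sC+y)=\sum_cn_{\omega-c}$ and $\wind(\bar\omega-y)=n_{\bar\omega}$. Subtracting the angle on $X'$ gives
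\[
2\pi(n_\Gamma-1)<\theta_{[j-m,j+m]}(\Gamma-y)<2\pi n_\Gamma .
\]
The ceilings are therefore the $n_\Gamma$, and $F=F_{j,m}$.
\end{proof}

\subsection{Decomposition into independent pieces}

Put $\phi_X=e^{\Phi_X}-1$. Then $\exp\sum_X\Phi_X$ is the sum of $\prod_{X\in\mathcal X}\phi_X$ over families $\mathcal X$ of intervals. A \emph{cut} of $\mathcal X$ is an integer that is interior to none of its members.

For $|Y|\le J$, let $\cI_Y$ be the sum of these products over the families of subintervals of $Y$ that have no cut in the interior of $Y$. Thus $\cI_Y=1$ if $|Y|=1$. Define $\cI_Y^{\rm cr}$ in the same way, using crooked intervals only.

By inclusion--exclusion, $\cI^{\rm cr}_Y$ is a signed sum, over the subdivisions of $Y$ into intervals $Y'$, of the products $\prod_{Y'}\exp\sum_{X\subset Y'\text{ crooked}}\Phi_X$. The two parts of Lemma~\ref{lem:local} then give
\begin{equation}\label{eq:cr}
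|\cI_Y^{\rm cr}|\le\exp\big(CL^{-1/4}(L|Y|+\cE_Y)\big).
\end{equation}
For straight $X$ we have $|\phi_X|\le e^{-2c_1L|X|}$ with some $c_1>0$. Hence, in an interval or a circle of length $M$,
\begin{equation}\label{eq:str}
\sum_{\substack{\mathcal X\text{ straight}\\ \sum|X|\ge b}}\ \prod_{X\in\mathcal X}|\phi_X|\le e^{-c_1Lb}\prod_X\big(1+e^{-c_1L|X|}\big)\le e^{M-c_1Lb}.
\end{equation}

\begin{lemma}[\textbf{Decay of irreducible pieces}]\label{lem:piece}\mbox{}\\
For each $\delta>0$ there is $c_\delta>0$ such that, for large $n_0$, all $2\le|Y|\le J$ and all $|v|=d$,
\[
|\cI_Y|\,e^{2r_0|Y|\cE_Y}\le\exp\big(-c_\delta L|Y|+\delta\Delta_Y(v)\big).
\]
\end{lemma}

\begin{proof}
Let $M=|Y|$. The crooked subintervals of $Y$ have a subfamily with the same union that covers each step at most twice. That union therefore has length at most $\Delta_Y(v)/(\eta^2L)$. Let $b$ be the number of integers interior to $Y$ but to no crooked subinterval. Then $b\ge M/2-\Delta_Y(v)/(\eta^2L)$.

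In a family that contributes to $\cI_Y$, the straight members have total length at least $b$. Fix them, and fix the set of cuts of the crooked members. The remaining sum is a product of factors $\cI^{\rm cr}$. By~\eqref{eq:cr} and~\eqref{eq:str}, for any $0<c\le c_1$,
\[
|\cI_Y|\le(2e)^M\exp\big(CL^{-1/4}(LM+\cE_Y)-cLM/2+c\eta^{-2}\Delta_Y(v)\big).
\]
Choose $c\le\eta^2\delta/2$, and use $\cE_Y\le4LM+2\Delta_Y(v)$ and $r_0M\le L^{-1/4}$.
\end{proof}

Call a subset of $\Z/k\Z$ \emph{admissible} if it divides $\R/k\Z$ into intervals $Y$ of length at most $J$, at least one of which has length one. The vertices at these times form a polygon, the \emph{skeleton}, with signed area $\cA_{\rm sk}$. We have
\begin{equation}\label{eq:areas}
\cA=\cA_{\rm sk}+\sum_Y\cA_Y,\qquad \cA_Y:=\frac12\sum_{i<j\text{ in }Y}\xi_i\wedge\xi_j,\qquad|\cA_Y|\le|Y|\cE_Y .
\end{equation}
For arbitrary loops, round or not, define
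\[
\cW_z(\omega):=\sum_{\text{admissible sets}}\mathbf 1_{\cA_{\rm sk}>0}\prod_Y\cI_Y,\qquad
G_n:=\sum_{k\le n}\frac1k\int[z^n]\big(w^ke^{\sigma(z)\cA}\,\cW_z\big)\dd\B_k .
\]

\begin{prop}[\textbf{Comparison with independent pieces}]\label{prop:model}\mbox{}\\
The difference $b_n-2\Re(e^{-\im\pi\alpha}G_n)$ is negligible.
\end{prop}

\begin{proof}
We first bound $\cW_z$. For each piece $Y$, take $v=v_i$ with some $i\in Y$. Then
\[
\Delta_Y(v)\le2\sum_{j\in Y}\|\gamma_j-v_j\iota\|^2+4L|Y|\min(2,2\pi J/k)^2 .
\]
If $kL\ge n/4$, the last term is $O(|Y|)$, and the decay in Lemma~\ref{lem:piece} absorbs it. Otherwise these terms add up to at most $16kL\le16\Delta$. With $\delta=c_0/36$ we get $|\cW_z|\le2^ke^{c_0\Delta/2}$.

Lemma~\ref{lem:conc} now shows that loops with $\Delta>\eta^3JL$ contribute negligibly, both to~\eqref{eq:one} and to $G_n$. There remain the round loops and their mirror images. In~\eqref{eq:one} their contributions are complex conjugate, since reflection reverses all angles. By~\eqref{eq:round} and~\eqref{eq:areas}, every skeleton of a round loop has positive area, and every skeleton of its mirror image has negative area. So the mirror images do not contribute to $G_n$.

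By Proposition~\ref{prop:reduction} and Lemma~\ref{lem:conc}, it is now enough to prove that
\begin{equation}\label{eq:diff}
\Big|\exp\sum_X\Phi_X-\cW_z\Big|\le e^{-cJL}\qquad\text{for round loops.}
\end{equation}
On an interval of length at most $J$, the $v_j$ vary by $o(d)$. So a crooked $X$ satisfies $\sum_{j\in X}\|\gamma_j-v_j\iota\|^2\ge\eta^2d^2|X|/4$. The union of all crooked intervals thus has length at most $8\Delta/(\eta d)^2\le J/2$.

The difference in~\eqref{eq:diff} is the sum over the families whose set of cuts is not admissible. The union of such a family is longer than $J$. Hence its straight members have total length at least $J/2$. Fix them, and fix the cuts of the crooked members, as in the previous proof. The nontrivial factors $\cI^{\rm cr}_Y$ have $\sum|Y|\le J/2$ and $\sum\cE_Y\le CJL$. By~\eqref{eq:cr} and~\eqref{eq:str}, the difference is at most $(2e)^k\exp(CL^{-1/4}JL-c_1JL/2)$. Since $k=o(JL)$, this proves~\eqref{eq:diff}.
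\end{proof}

\subsection{Summation over Landau levels}

Let $\mathbb P_M$ be Wiener measure on $Y=[0,M]$. Let $\cK_M(x)\dd x$ be the image of $w^M\cI_Ye^{\sigma(z)\cA_Y}\dd\mathbb P_M$ under the endpoint map. These kernels are radial, and $\cK_1=wg$ with $g(x)=e^{-|x|^2/2}/(2\pi)$. Put $\cK'=\sum_{M=2}^J\cK_M$. Define $\cK^{\rm abs}$ like $\cK'$, with each weight replaced by the supremum of its modulus over $|z|\le r_0$.

For $|v|=d$, the measure $e^{v\cdot x}\dd\mathbb P_M$ is $e^{LM}$ times the law of Brownian motion with drift $v$. Under that law, the mean of $e^{\Delta_Y(v)/4}$ is at most $C^M$. Also $|\sigma\cA_Y|+r_0|x|^2\le2r_0M\cE_Y$. Apply Lemma~\ref{lem:piece} with $\delta=1/4$ and average over the direction of $v$. With $I_0$ the modified Bessel function, we find
\begin{equation}\label{eq:kernel}
\int\cK^{\rm abs}(x)\,I_0(d|x|)\,e^{r_0|x|^2}\dd x\le\sum_{M\ge2}\big(Cr_0e^{L-cL}\big)^M\le n_0^{-c}.
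\end{equation}

Let $\cN_z$ be the image of the measure
\[
\sum_{m\ge1}\frac1m\Big(\prod_{i=1}^m(\cK_1+\cK')(x_i)-\prod_{i=1}^m\cK'(x_i)\Big)\,\delta\Big(\sum_ix_i\Big)\dd x_1\cdots\mathrm dx_m
\]
under the map $A=\frac12\sum_{i<j}x_i\wedge x_j$. Every term contains a Gaussian factor, against which the delta function is integrated. Since $|A|\le(\sum|x_i|)^2$, the bound~\eqref{eq:kernel} gives $\int e^{\sqrt{|A|}}\dd|\cN_z|\le1$. The measure $\cN_z$ is even, because the kernels are radial.

The law of the steps under $\B_k$ is cyclically invariant. So $1/k$ times a sum over subsets of $\Z/k\Z$ with $m$ points equals $1/m$ times a sum over compositions of $k$ into $m$ parts. By~\eqref{eq:areas} and $\sigma(0)=0$,
\begin{equation}\label{eq:moments}
G_n=\sum_{j=0}^n[z^n]\,\frac{\sigma(z)^j}{j!}\int_{A>0}A^j\,\cN_z(\mathrm dA).
\end{equation}

To compute the Fourier transform of $\cN_z$, let $\varphi_{\lambda,s}(r)$ be the regular solution of
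\[
\varphi''+\varphi'/r=(2\lambda-s^2r^2/4)\,\varphi,\qquad\varphi(0)=1 .
\]
It is entire in $(\lambda,s^2)$. Define
\[
\kappa_1:=\int\cK_1(x)\varphi_{\lambda,s}(|x|)\dd x,\qquad
\kappa':=\int\cK'(x)\varphi_{\lambda,s}(|x|)\dd x,
\]
\[
f(\lambda,s,z):=-\ln\Big(1-\frac{\kappa_1}{1-\kappa'}\Big).
\]

\begin{lemma}[\textbf{Landau level formula}]\label{lem:landau}\mbox{}\\
Let $|s|,|z|\le r_0$. For real $\lambda\le0$, the function $f$ is holomorphic and $|f|\le e^{\lambda/2}$. For complex $|\lambda|\le L$,
\begin{equation}\label{eq:kappa}
\frac{\kappa_1}{1-\kappa'}=w\,e^{\lambda+\epsilon},\qquad\text{with $\epsilon$ holomorphic and }|\epsilon|\le n_0^{-c}.
\end{equation}
For $0<B\le r_0$,
\begin{equation}\label{eq:landau}
\widehat\cN_z(B):=\int e^{\im BA}\,\cN_z(\mathrm dA)=\frac B{2\pi}\sum_{\ell\ge0}f\big(-B(\ell+\tfrac12),\im B,z\big).
\end{equation}
\end{lemma}

\begin{proof}
With $s=\im B$, we have $\varphi_{\lambda,s}(r)=e^{-Br^2/4}\,{}_1F_1(\frac12+\frac\lambda B;1;\frac{Br^2}2)$. Termwise integration gives
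\[
\kappa_1=w\,(1+s^2/4)^{-1/2}\exp\Big(\frac{2\lambda}s\arctan\frac s2\Big).
\]
Fix $R>0$ and put $\Omega^2=2|\lambda|+|s|^2R^2/4$. Iterating the Volterra form of the equation on $[0,R]$ gives
\[
|\varphi(R)|\le I_0(\Omega R)\le I_0\big(\sqrt{2|\lambda|}\,R\big)\,e^{|s|R^2/2}.
\]
If $\lambda\le0$, the energy $H=|\varphi'|^2+\Omega^2|\varphi|^2$ satisfies $H'\le|s|^2R^2|\varphi||\varphi'|\le|s|RH$ on $[0,R]$. In that case $|\varphi(R)|\le e^{|s|R^2/2}$. By~\eqref{eq:kernel}, $\kappa'$ is holomorphic, and $|\kappa'|\le n_0^{-c}$ both for $\lambda\le0$ and for $|\lambda|\le L$. The first two claims follow.

For $\lambda=-B(\ell+\frac12)$ and $s=\im B$, the solution is the Laguerre function $\varphi_\ell$ of the $\ell$-th Landau level. Consider the twisted convolution
\[
(K\times h)(x)=\int K(y)h(x-y)e^{\im B\,y\wedge x/2}\dd y .
\]
The $\varphi_\ell$ are bounded by one, form an orthogonal basis of the radial functions in $L^2(\R^2)$, and satisfy $\varphi_\ell\times\varphi_{\ell'}=\frac{2\pi}B\delta_{\ell\ell'}\varphi_\ell$; see~\cite{Tha}. Hence $K\times\varphi_\ell=(\int K\varphi_\ell)\varphi_\ell$ for radial $K\in L^1$. The expansion $g=\frac B{2\pi}\sum_\ell(\int g\varphi_\ell)\varphi_\ell$ converges uniformly.

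Each term of $\widehat\cN_z(B)$ is an iterated twisted convolution evaluated at $0$. By cyclic symmetry we may put a Gaussian factor last. This gives
\[
\widehat\cN_z(B)=\frac B{2\pi}\sum_\ell\sum_{m\ge1}\frac{(\kappa_1+\kappa')^m-(\kappa')^m}m ,
\]
which is~\eqref{eq:landau}.
\end{proof}

Formula~\eqref{eq:moments} involves positive areas only. We recover these one-sided moments by a Mellin transform.

\begin{lemma}[\textbf{Integral formula}]\label{lem:mellin}\mbox{}\\
Let $u(z)=\sigma(z)/(2\pi)$, and let $F_t(z)=f(tu(z),\sigma(z),z)$ near $z=0$. Then
\begin{equation}\label{eq:integral}
G_n=\frac1{2\pi}\int_0^\infty\frac{[z^n]\big(uF_t\big)}{e^t+1}\dd t+O(r_0^{-n}).
\end{equation}
\end{lemma}

\begin{proof}
We show that, for $j\ge0$ and uniformly in $z$,
\begin{equation}\label{eq:onesided}
\Big|\frac1{j!}\int_{A>0}A^j\dd\cN_z-\frac1{2\pi}\int_0^\infty[s^j]\Big(\frac s{2\pi}f\Big(\frac{ts}{2\pi},s,z\Big)\Big)\frac{\mathrm dt}{e^t+1}\Big|\le C\Big(\frac2{r_0}\Big)^j .
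\end{equation}
Since $|\sigma|\le r_0/3$, inserting this in~\eqref{eq:moments} and using Cauchy's estimate proves the lemma. The case $j=0$ is clear, so let $j\ge1$.

For a function $h$ on $(0,\infty)$, set
\[
Th(p):=-\frac{\sin(\pi p/2)}\pi\int_0^\infty B^{-p-1}h(B)\dd B,
\]
where the integrals over $(0,1)$ and $(1,\infty)$ are separately continued meromorphically in $p$. Constants have transform zero. For $0<\Re p<2$,
\[
\int_0^\infty B^{-p-1}(\cos BA-1)\dd B=-\frac{\pi|A|^p}{2\Gamma(p+1)\sin(\pi p/2)} .
\]
As $\cN_z$ is even, continuation gives $T\widehat\cN_z(j)=\frac1{j!}\int_{A>0}A^j\dd\cN_z$.

Expand $f=\sum_lf_l(\lambda)s^{2l}$. Then $|f_l|\le r_0^{-2l}e^{\lambda/2}$ for $\lambda\le0$. Put
\[
H_l(B):=\frac B{2\pi}\sum_{\ell\ge0}f_l\big(-B(\ell+\tfrac12)\big),\qquad\text{so that}\quad|H_l|\le r_0^{-2l}.
\]
For $\Re p<0$, the Mellin integral of $H_l$ is $\frac1{2\pi}\zeta_{\rm H}(1-p,\frac12)\int_0^\infty E^{-p}f_l(-E)\dd E$, where $\zeta_{\rm H}$ is the Hurwitz zeta function. Hurwitz's formula reads
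\[
\zeta_{\rm H}(1-p,\tfrac12)=-\frac{2\cos(\pi p/2)}{(2\pi)^p}\int_0^\infty\frac{t^{p-1}\dd t}{e^t+1}\qquad(\Re p>0).
\]
At an integer $p=i\ge1$, the continuation of $\frac{\sin\pi p}\pi\int_0^\infty E^{-p}f_l(-E)\dd E$ equals $[\lambda^{i-1}]f_l$. Thus
\[
TH_l(i)=\frac{[\lambda^{i-1}]f_l}{(2\pi)^{i+1}}\int_0^\infty\frac{t^{i-1}\dd t}{e^t+1}.
\]
Moreover $T((\im B)^{2l}H_l)(j)=TH_l(j-2l)$. The difference in~\eqref{eq:onesided} is therefore $TR(j)$, where
\[
R:=\widehat\cN_z-\sum_{2l<j}(\im B)^{2l}H_l .
\]

For $B\ge r_0/2$ we have $|R|\le C(2B/r_0)^{j-1}$. For $B\le r_0/2$, \eqref{eq:landau} gives $|R|\le C(B/r_0)^{j'}$, where $j'$ is the least even integer with $j'\ge j$. So the integral defining $TR(p)$ converges for $j-1<p<j'$. Let $p\uparrow j$. If $j$ is odd, the integral is $O((2/r_0)^j)$. If $j$ is even, there is an extra factor $1/(j-p)$, which the sine cancels. This proves~\eqref{eq:onesided}.
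\end{proof}

\subsection{The saddle point}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By~\eqref{eq:Psi}, $u(z)=\sum_{j\ge1}u_jz^j=u_1z(1+O(L^{-3}))$, with $u_1=\im c_\alpha e^{\im\pi\alpha}$. We evaluate~\eqref{eq:integral} in three steps.

\emph{Step 1: the tails.} If $|z|\le\min(r_0,(L-2\ln L)/(c_\alpha t))$, then~\eqref{eq:kappa} has modulus at most $1/2$ at $\lambda=tu(z)$. Hence
\[
\big|[z^n](uF_t)\big|\le r_0^{-n}+\Big(\frac{c_\alpha t}{L-2\ln L}\Big)^n .
\]
The integral of $t^ne^{-t}$ outside $[n_0/2,3n_0/2]$ is at most $n!\,e^{-cn}$. So this part of~\eqref{eq:integral} is negligible.

\emph{Step 2: the nearest singularity of $F_t$.} For complex $t$ with $|t/n_0-1|\le3/4$, let $W=W(t)$ solve $W+\ln W=\ln(\im c_\alpha t)$, with principal logarithms. Then $W=L-\ln L+O(1)$, and $\Im W=\pi/2+O(1/L)$ for real $t$. Put $\chi=u_1tz$. For $|\chi|\le L-1$ we have $|z|\le r_0/4$ and $|tu(z)|\le L$, and~\eqref{eq:kappa} continues $e^{-F_t}$ as
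\begin{equation}\label{eq:lambert}
e^{-F_t}=1-\frac\chi W\,e^{\chi-W+O(L^{-2})}.
\end{equation}
In the disc $|\chi-W|\le5$ this has modulus at least $c|\chi-W|-CL^{-2}$. By Rouch\'e's theorem it has exactly one zero $\chi_t$ there. This zero is simple, holomorphic in $t$, and equal to $W+O(L^{-2})$. Let $z_t=\chi_t/(u_1t)$.

Now let $t$ be real, and consider the disc $|\chi|\le|W|+1/L$. Where $\Re(\chi-W)\le-1/L$, the last term in~\eqref{eq:lambert} has modulus at most $1-1/(2L)$. Elsewhere in the disc, $(\Im\chi)^2\le\pi^2/4+4+o(1)$, so $|\chi-W|\le5$. Thus $\chi_t$ is the only zero in the disc, and $|e^{-F_t}|\ge c/L$ on its boundary. In the variable $z$, its radius $\rho_t$ satisfies $\rho_t\ge|z_t|e^{1/(2L^2)}$.

The function $F_t+\ln(1-z/z_t)$ is holomorphic on this disc, vanishes at $0$, and has real part at most $\ln(CL)$. By Carath\'eodory's inequality, its $j$-th coefficient is at most $2\ln(CL)\rho_t^{-j}$ in modulus. Therefore
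\begin{equation}\label{eq:coef}
[z^n](uF_t)=\frac{z_t^{-n}}n\sum_{j=1}^{n-1}\frac n{n-j}\,u_jz_t^j+O\big(|z_t|^{-n}e^{-n/(2L^2)}\big).
\end{equation}
The sum is holomorphic in $t$. It equals $u_1z_t(1+o(1))$, also for complex $t$, because $n/(n-j)\le j+1$ and $|u_j|\le CL^{-3}r_0^{1-j}$ for $j\ge2$.

\emph{Step 3: the integral over $t$.} With $t=n_0\tau$,
\[
e^{-t}z_t^{-n_0}=\Big(\frac{u_1n_0}L\Big)^{n_0}e^{n_0\psi(\tau)},\qquad\psi(\tau):=\ln\tau-\tau-\ln(\chi_t/L).
\]
For $|\tau-1|\le2/3$, Cauchy's estimates give
\[
\psi'=\frac1\tau-1-\frac1{\tau(1+W)}+O(L^{-3}),\qquad\psi''=-\frac1{\tau^2}+O(L^{-1}).
\]
On $[\frac12,\frac32]$, the function $\Re\psi$ is uniformly concave, with maximum at some $\tau_1=1+O(1/L)$. There $\psi'(\tau_1)=\im\Im\psi'(\tau_1)=O(L^{-2})$. So $\psi$ has a critical point $\tau_*=\tau_1+O(L^{-2})$, and
\begin{equation}\label{eq:loss}
\psi(\tau_*)=\psi(\tau_1)+O(L^{-4}).
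\end{equation}

Put $t_*=n_0\tau_*$ and $z_*=z_{t_*}$. For the main term of~\eqref{eq:coef}, move the contour to the horizontal segment through $\tau_*$. The two connecting segments give exponentially smaller contributions. The factor $(z_t/z_*)^{1+n_0-n}$ is $e^{O(L^2|\tau-\tau_*|)}$, and $L^2=o(\sqrt{n_0})$. Laplace's method shows that the main term contributes
\begin{equation}\label{eq:main}
(1+o(1))\,\frac{u_1e^{-t_*}}{\sqrt{2\pi n_0}}\;z_*^{1-n}
\end{equation}
to $G_n$. We integrate the error in~\eqref{eq:coef} along the real segment. By~\eqref{eq:loss}, its size relative to~\eqref{eq:main} is at most $\exp(CnL^{-4}-n/(2L^2))=o(1)$.

Let $Z=e^{-\im\pi\alpha}u_1z_*e^{-t_*}/\sqrt{2\pi n_0}$. We have $\Re\chi_{t_*}=L+O(\ln L)$, $\Im\chi_{t_*}=\pi/2+o(1)$, $\tau_*=1+O(1/L)$ and $\arg\tau_*=O(L^{-2})$. These give~\eqref{eq:zstar}. In particular, negligible quantities are $o(|Zz_*^{-n}|)$. Proposition~\ref{prop:model} and Lemma~\ref{lem:mellin} now yield the theorem.
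\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By~\eqref{eq:zstar}, the distance from $\arg z_*$ to $\pi\Z$ is at least $1/L$ for large $n_0$. This includes the case $\alpha=1/2$. As $n$ runs through $[n_0,n_0+L^2]$, the argument of $Zz_*^{-n}$ therefore cannot stay within $\pi/6$ of $\pi/2+\pi\Z$. So some $n$ in this range satisfies
\[
|b_n|\ge\tfrac12|Zz_*^{-n}|\ge\fM_n\,e^{-Cn\ln L/L}.
\]
Together with Theorem~\ref{thm:upper}, this proves the formula for $b_n$.

For a formal series $F=\sum F_nz^n$, write $\operatorname{gr}F=\limsup_n\frac{\ln n}n|F_n|^{1/n}$. If $\operatorname{gr}F<\beta$ and $s_n=\ln n/(\beta n)$, dominated convergence gives
\begin{equation}\label{eq:trunc}
\sum_{j=2}^n|F_j|\,s_n^{j-1}\to0 .
\end{equation}
Suppose $F_0=0\ne F_1$. By Lagrange's formula, the $n$-th coefficient of the inverse series is $\frac1n[z^{n-1}](z/F)^n$. Truncate $F$ at order $n$ and apply Cauchy's estimate at radius $s_n$. By~\eqref{eq:trunc}, $\operatorname{gr}F^{-1}\le\operatorname{gr}F/|F_1|$. Exchanging $F$ and $F^{-1}$ gives equality. The same truncation shows that exponentials and logarithms preserve $\operatorname{gr}$, as does a shift of the index.

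The series $\rho(z)$ has $\operatorname{gr}=c_\alpha/e$ and first coefficient $1/(2\pi)$. Its inverse $z(\rho)$ thus has $\operatorname{gr}=2\pi c_\alpha/e$. The formal relation $\mathrm dP=\rho\dd\ln z$ gives
\[
\ln\frac{z(\rho)}{2\pi\rho}=\sum_{n\ge2}\frac n{n-1}\,a_n\rho^{n-1},
\]
and the formula for $a_n$ follows.
\end{proof}

\section{Relation with the pressure}\label{sec:pressure}

We now prove Theorem~\ref{thm:pressure}. In this section $\alpha$ is any real number, and no constant depends on it. We resum the gas enclosed by each group of loops, and control it by the positivity of the canonical partition functions.

A \emph{tile} is a closed unit square with integer corners. For a finite set $\Omega$ of tiles, $\Xi_\Omega$ denotes the partition function of the interior of their union. In~\eqref{eq:loopgas}, this means that the loops touch only tiles of $\Omega$.

\begin{lemma}[\textbf{Rotated fugacities}]\label{lem:positive}\mbox{}\\
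Let $0\le z\le1/8$, $z'\in\mathbb C$ and $\delta=|z'-z|\le c/|\Omega|$. Then $\Xi_\Omega(z')\ne0$, and for all real $\vartheta$,
\[
|\Xi_\Omega(z'e^{\im\vartheta})|\le e^{C\delta|\Omega|}\,|\Xi_\Omega(z')| .
\]
\end{lemma}

\begin{proof}
The coefficients of $\Xi_\Omega$ are traces of positive operators. Hence $\ln\Xi_\Omega(r)$ is nonnegative and convex in $\ln r$. By~\eqref{eq:loopgas}, it is at most $r|\Omega|$. For $r\le1/4$, its derivative in $r$ is therefore at most $\ln\Xi_\Omega(2r)/(r\ln2)\le3|\Omega|$. So $\Xi_\Omega(z+\delta)\le e^{3\delta|\Omega|}\Xi_\Omega(z)$. Positivity also gives
\[
|\Xi_\Omega(z'e^{\im\vartheta})|\le\Xi_\Omega(z+\delta),\qquad|\Xi_\Omega(z')-\Xi_\Omega(z)|\le\Xi_\Omega(z+\delta)-\Xi_\Omega(z).
\]
These three inequalities imply the claim.
\end{proof}

A \emph{contour} $\Gamma$ is a nonempty finite set of tiles whose union is connected. Its \emph{holes} are the bounded components $O$ of the complement of that union. Write $O^\circ$ for the set of tiles contained in $O$, so that $\sum_O|O^\circ|\le|\Gamma|^2$. Each hole is simply connected, and so is the union of $\Gamma$ with its holes.

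Let $\pi_z^\Gamma$ be the complex measure on loop configurations in~\eqref{eq:loopgas}, restricted to the configurations that touch exactly the tiles of $\Gamma$. Let $m_O$ be the total winding number of such a configuration around the hole $O$. Define
\[
K_z(\Gamma):=\int\prod_O\frac{\Xi_{O^\circ}(ze^{2\pi\im\alpha m_O})}{\Xi_{O^\circ}(z)}\dd\pi_z^\Gamma .
\]

\begin{lemma}[\textbf{Contour representation}]\label{lem:contour}\mbox{}\\
For each $\tau>0$ there is $z_0>0$ such that, for $0\le z\le z_0$,
\[
\Xi_{\Lambda_R}(z)=\sum_{\{\Gamma_i\}}\prod_iK_z(\Gamma_i).
\]
The sum runs over families of mutually non-touching contours in $\overline{\Lambda_R}$. For complex $z$ within distance $c_\tau|\Gamma|^{-2}$ of $[0,z_0]$, the weight $K_z(\Gamma)$ is holomorphic and $|K_z(\Gamma)|\le2e^{-\tau|\Gamma|}$.
\end{lemma}

\begin{proof}
The tiles touched by a loop configuration split into non-touching contours. Call one \emph{external} if it lies in no hole of another. Fix the external contours and the loops on them. The other loops form arbitrary configurations in the sets $O^\circ$.

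By Lemma~\ref{lem:gauge}, loops that belong to different external contours, or to different holes, have linking number zero. A loop of length $k$ in a hole $O$ has total linking number $km_O$ with the loops on the external contours. The gas in $O^\circ$ thus has fugacity $ze^{2\pi\im\alpha m_O}$, and
\[
\Xi_{\Lambda_R}(z)=\sum_{\text{external families}}\ \prod_\Gamma\Big(K_z(\Gamma)\prod_{O\text{ hole of }\Gamma}\Xi_{O^\circ}(z)\Big).
\]
The same identity holds for each $\Xi_{O^\circ}$, since a contour inside $O$ has its holes inside $O$. Iteration gives the representation.

Let $\#\omega$ be the number of tiles touched by $\omega$. Cut a Brownian path each time it has moved by a distance one. Each part touches at most $16$ tiles. The durations are independent and identically distributed, and their Laplace transform tends to zero at infinity. By Chebyshev's inequality, the number of parts up to time $k/2$ has every exponential moment, with a bound exponential in $k$. Each half of a bridge has bounded density with respect to Wiener measure. The Cauchy--Schwarz inequality then gives $\int e^{(\tau+1)\#(y+\omega)}\dd\B_k\le C_\tau^k$, uniformly in $y$.

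For $|z|\le2z_0$ and small $z_0$, the total variation of $\pi_z^\Gamma$ is therefore at most
\[
e^{-(\tau+1)|\Gamma|}\exp\Big(|\Gamma|\sum_{k\ge1}(C_\tau|z|)^k\Big)\le e^{-\tau|\Gamma|}.
\]
By Lemma~\ref{lem:positive}, the product over the holes is holomorphic and bounded by $2$ in the stated neighbourhood.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
At most $C^l$ contours with $l$ tiles contain a given tile. Fix $\tau$ so large that~\eqref{eq:KP} holds for the hard-core gas of contours with activities $2e^{-(\tau-1)|\Gamma|}$ and $a(\Gamma)=|\Gamma|$. By Lemma~\ref{lem:contour}, $\ln\Xi_{\Lambda_R}(z)$ is then an absolutely convergent sum over clusters of contours.

Consider the clusters of total size $l$ that contain a given tile. Their terms are holomorphic within distance $cl^{-2}$ of $[0,z_0]$. By~\eqref{eq:trees}, the suprema of their moduli there add up to at most $Ce^{-l}$. By Cauchy's estimate, their $j$-th derivatives on $[0,z_0]$ add up in modulus to at most $C\,j!\,(l^2/c)^je^{-l}$. This is summable in $l$.

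Translation invariance and dominated convergence now show that $R^{-2}\ln\Xi_{\Lambda_R}$ converges in $C^j([0,z_0])$ for every $j$. In particular $P^{(n)}(0)/n!=b_n$. The density $zP'(z)$ has derivative $1/(2\pi)$ at $0$, so it has a smooth inverse near $0$. The Taylor series of $P$ in the density is then $\sum a_n\rho^n$, by the definition of the $a_n$.
\end{proof}

\end{document}
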